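\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Mt}{\widetilde M}
\newcommand{\Eg}{E^{\mathrm{geo}}}

\begin{document}
\title{Hofer flats without dynamical assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed symplectic manifold whose fundamental group splits as a non-trivial amalgam or HNN extension, as happens whenever $b_1(M)>0$. We prove that $\Ham(M)$ has infinite diameter for both the Hofer and the spectral metric, and contains an isometrically embedded flat of infinite dimension. We make the technical assumption of strong semipositivity, which holds in dimension four and for monotone, aspherical and Calabi--Yau manifolds. The main tool is Floer theory with coefficients in a completed group ring, like those in Abouzaid's work on mirror symmetry, controlled by a reverse isoperimetric inequality.
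\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the main result}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, with fundamental group $\pi$. The group $\Ham(M)$ carries Hofer's norm
\[
\|\varphi\|=\inf_{\varphi_H=\varphi}\int_0^1(\max H_t-\min H_t)\,dt,
\]
where $\varphi_H$ is the time-one map of $H$. It also carries the spectral norm $\gamma\le\|\cdot\|$, recalled in Section \ref{sec:coh}. A long-standing conjecture asserts that Hofer's norm is always unbounded. The spectral norm is bounded on $\mathbb{CP}^n$ \cite{EP03}, but is expected to be unbounded whenever $\omega$ vanishes on $\pi_2(M)$; see \cite{KS,Mai}. We prove both statements under a hypothesis on $\pi$.

In order to use only classical transversality methods, we assume throughout that $M$ is \emph{strongly semipositive} \cite{Sei}:
\begin{equation}\label{eq:semipos}
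\text{no class $A\in\pi_2(M)$ has $\omega(A)>0$ and $2-n\le c_1(A)<0$.}
\end{equation}
This holds in dimension four, if $M$ is positively monotone, and if $\omega$ or $c_1$ vanishes on $\pi_2(M)$.

We say that $\pi$ \emph{splits} if it acts on a tree without inversions and without a global fixed point. Equivalently, it is a non-trivial amalgam or an HNN extension \cite{Ser}.

\begin{thm}\label{thm:main}
If $\pi$ splits, there is a homomorphism $\Phi\colon C^\infty_c((0,1))\to\Ham(M)$ such that
\[
\gamma(\Phi(h))=\|\Phi(h)\|=\max h-\min h .
\]
In particular, $\Ham(M)$ has infinite diameter for both metrics, and contains an isometric copy of $(\bR^N,\ell^\infty)$ for every $N$.
\end{thm}

When $b_1(M)>0$, the flats are as explicit as one could ask.

\begin{thm}\label{thm:circle}
Let $\theta\colon M\to S^1$ be a smooth map which is not null-homotopic. For every $h\in C^\infty(S^1)$,
\[
\gamma(\varphi_{h\circ\theta})=\|\varphi_{h\circ\theta}\|=\max h-\min h .
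\]
Thus the flow of $h\circ\theta$ minimises Hofer's length for all time.
\end{thm}

The map $\theta$ is arbitrary. Its levels may be singular and may carry any contractible closed characteristics, and $M$ may be uniruled.

\begin{rem}
These results fall short of the full conjectures in two ways. First, they say nothing when $\pi$ does not split, for example when $M$ is simply connected. Second, they assume \eqref{eq:semipos}. We expect virtual techniques to remove the second restriction, but do not claim this here.
\end{rem}

\subsection{Earlier work}
Hofer's norm is known to be unbounded for surfaces of positive genus and products with them \cite{LM,LP}, for the sphere \cite{Pol}, for aspherical manifolds \cite{Sch,Ost}, for $\mathbb{CP}^n$ \cite{EP03}, and under various conditions on quantum homology \cite{McD}. Py \cite{Py} obtained quasi-flats from $\pi_1$-injective Lagrangians of non-positive curvature. Polterovich and Shelukhin \cite{PS} obtained isometric flats for the sphere.

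Two results are closest to ours. Usher \cite{Ush} constructed infinite dimensional quasi-flats when $M$ has a non-constant autonomous Hamiltonian all of whose contractible closed orbits are constant. Mailhot \cite{Mai} proved that $\gamma$ is unbounded on aspherical manifolds containing an incompressible Liouville domain with non-zero symplectic cohomology. Each of them starts from a symplectic structure inside $M$ whose existence is not known in general, whereas Theorem \ref{thm:main} starts from $\pi$. To our knowledge, its conclusion about $\gamma$ is new even in the aspherical case.

\subsection{Completed group rings as local systems}
Abouzaid \cite{Abo} equips a Lagrangian torus with local systems of infinite rank, obtained by completing its group ring, and requires all operations to be continuous. A reverse isoperimetric inequality, going back to Groman and Solomon \cite{GS}, bounds the distance that a curve travels in the universal cover by its energy. This makes the operations converge. Computations are then localised using homotopies which converge like geometric series.

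We use a similar completion in Hamiltonian Floer theory, with the possibly non-abelian group $\pi$ in place of the lattice. The coefficients form the completed group ring
\[
\Lambda\langle\pi\rangle=\Big\{\sum_{g\in\pi}c_g\,g\ :\ c_g\in\Lambda,\ \val c_g\to+\infty\Big\}
\]
over the Novikov field $\Lambda$. For $\pi=\bZ^n$, this is the affinoid ring which \cite{Abo} attaches to a point. The resulting complex lives on the universal cover $\Mt$. Since curves travel a bounded distance per unit of energy, we may change the Hamiltonian independently on different sheets.

Three other ingredients are borrowed. The use of $\Mt$ in Hofer geometry is due to Lalonde and McDuff \cite{LM}. Diameter estimates for Floer trajectories in open manifolds were developed by Groman \cite{Gro}. Our gluing lemma, which plays the part of Tate acyclicity in \cite{Abo}, adapts Varolgunes's proof of the Mayer--Vietoris property \cite{Var}; see \cite{Tan,MSV} for related inequalities between spectral invariants.

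\subsection{A summary of the proof}
Consider a Hamiltonian with a deep well in a region $K$ whose fundamental group has infinite index in $\pi$. We show that the well does not lower the spectral invariant of the point class. In $\Mt$, a point can be moved arbitrarily far from any one lift of $K$, and that lift then has no effect in a given range of energy. The gluing lemma passes from single lifts to finitely many. All remaining lifts are already far from the point.

A splitting of $\pi$ provides a family of disjoint closed sets whose complements are regions of this kind. Comparing two of them gives the lower bound for $\gamma$.

\subsection{Outline of the paper}
Section \ref{sec:coh} reduces the main results to a locality theorem for the point class. Section \ref{sec:chain} proves that theorem, using the estimates of Appendix \ref{sec:app}.

\section{Cohomological constructions}\label{sec:coh}

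\subsection{Statement of the cohomological results}
Let $\Lambda$ be the field of series $\sum_i c_iT^{\lambda_i}$, with $c_i\in\bZ/2$ and real exponents $\lambda_i\to+\infty$. Let $\val$ denote the lowest exponent. It extends to a valuation on the quantum cohomology ring $QH=H^*(M;\bZ/2)\otimes\Lambda$. We write $\pt$ for the class dual to a point.

We use the convention $\omega(X_H,\cdot)=dH$. Let $u$ be a finite energy solution of
\begin{equation}\label{eq:floer}
\partial_su+J_{s,t}(\partial_tu-X_{H_s})=0,
\end{equation}
converging to orbits $x_\pm$ of $H_\pm$ as $s\to\pm\infty$. Its geometric energy $\Eg(u)=\int|\partial_su|^2$ and topological energy $E(u)$ are related by
\begin{equation}\label{eq:energy}
E(u):=\int u^*\omega+\int H_+(x_+)-\int H_-(x_-)=\Eg(u)+\iint(\partial_sH_s)(u)\,ds\,dt .
\end{equation}

For non-degenerate $H$, the Floer complex $CF(H)$ has the contractible $1$-periodic orbits as a basis over $\Lambda$. The valuation of a cochain is the least valuation of its coefficients. Every operation counts solutions with input $x_-$, output $x_+$ and weight $T^{E(u)}$. The PSS isomorphism \cite{PSS} identifies $HF(H)$ with $QH$, compatibly with continuation maps. For $0\ne a\in QH$, put
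\[
\rho(a,H)=\sup\{\val y:\ y\in CF(H)\text{ is a cocycle representing }a\}.
\]
Up to sign conventions, these are the spectral invariants of Schwarz and Oh. They are finite, extend continuously to all $H$, and have the following properties \cite{Sch,Oh,Ush08,Sei}, \cite[Chapter 12]{MS}. Here $H\#G$ generates the composed flow and $\overline H$ generates the inverse flow.
\begin{enumerate}
\item[(S1)] $\rho(a,0)=\val a$, and $\rho(a,H)-\rho(a,G)\ge\int_0^1\min(H_t-G_t)\,dt$.
\item[(S2)] $\rho(a*b,H\#G)\ge\rho(a,H)+\rho(b,G)$ whenever $a*b\neq0$.
\item[(S3)] If $\varphi_H=\varphi_G$, there is an invertible $\sigma\in QH$ with $\rho(a,G)=\rho(\sigma*a,H)$ for all $a\ne0$.
\end{enumerate}
The element $\sigma$ is a Seidel element multiplied by a power of $T$. Define
\[
\gamma(G)=-\rho(1,G)-\rho(1,\overline G),\qquad \gamma(\varphi)=\inf_{\varphi_G=\varphi}\gamma(G).
\]
By (S1) and (S2), $\gamma$ is subadditive and bounded above by Hofer's norm.

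\begin{defin}
A closed set $Z\subset M$ is \emph{cutting} if, for each component $V$ of $M\setminus Z$, the image of $\pi_1(V)$ has infinite index in $\pi$.
\end{defin}

A cutting set is necessarily non-empty. The following locality theorem is proved in Section \ref{sec:chain}.

\begin{thm}\label{thm:local}
If $Z$ is cutting, then every Hamiltonian $H$ satisfies
\[
\rho(\pt,H)\ge\int_0^1\min_ZH_t\,dt .
\]
\end{thm}

The next two statements are proved in Sections \ref{sec:norm} and \ref{sec:split}.

\begin{prop}\label{prop:two}
If $Z_0$ and $Z_1$ are cutting and $H$ is autonomous, then
\[
\gamma(\varphi_H)\ge\min_{Z_1}H-\max_{Z_0}H .
\]
\end{prop}

\begin{lem}\label{lem:split}
If $\pi$ splits, there are an open set $V\subset M$ and a smooth proper map $\tau\colon V\to(0,1)$ all of whose levels are cutting.
\end{lem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:circle}]
For Theorem \ref{thm:main}, let $\Phi(h)$ be the time-one map of $h\circ\tau$, extended by zero. These Hamiltonians Poisson commute, so $\Phi$ is a homomorphism. Apply Proposition \ref{prop:two} to levels of $\tau$ on which $h$ is maximal and minimal. This gives
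\[
\max h-\min h\le\gamma(\Phi(h))\le\|\Phi(h)\|\le\max h-\min h .
\]
Choosing $N$ functions with disjoint supports, each with range $[-\frac12,\frac12]$, gives a copy of $(\bR^N,\ell^\infty)$.

For Theorem \ref{thm:circle}, a loop which misses a level of $\theta$ lies in the kernel of $\theta_*\colon\pi\to\bZ$. This kernel has infinite index. Hence every level of $\theta$ is cutting, and the same argument applies.
\end{proof}

\subsection{From locality to norms}\label{sec:norm}
We must bound $\gamma(G)$ for every $G$ generating $\varphi_H$, without any knowledge of the Seidel element. We do so by comparing two classes related by multiplication by $\pt$, an operation which commutes with that element.

\begin{proof}[Proof of Proposition \ref{prop:two}]
Put $m_1=\min_{Z_1}H$ and $m_0=\max_{Z_0}H$. Theorem \ref{thm:local} gives
\[
\rho(\pt,H)\ge m_1,\qquad\rho(\pt,-H)\ge-m_0 .
\]
If $\pt*x=\pt$, then (S1) and (S2) give $0=\rho(\pt,0)\ge\rho(\pt,-H)+\rho(x,H)$. Therefore
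\begin{equation}\label{eq:x}
\pt*x=\pt\quad\Longrightarrow\quad\rho(x,H)\le m_0 .
\end{equation}

Multiplication by $\pt$ is a linear endomorphism of a finite dimensional space over the complete field $\Lambda$. It thus has a bounded right inverse on its image: there is a constant $C_M$ such that each $b\in\pt*QH$ equals $\pt*a$ for some $a$ with $\val a\ge\val b-C_M$.

Let $\varphi_G=\varphi_H$, and take $\sigma$ as in (S3). Set $b=\sigma^{-1}*\pt$ and choose $a$ as above. Then $\pt*(\sigma*a)=\pt$, so (S3) and \eqref{eq:x} give
\[
\rho(b,G)=\rho(\pt,H)\ge m_1,\qquad\rho(a,G)=\rho(\sigma*a,H)\le m_0 .
\]
On the other hand, (S1) and (S2) give
\[
\rho(b,G)\le\val b-\rho(1,\overline G),\qquad\rho(a,G)\ge\val a+\rho(1,G).
\]
Subtracting, we obtain $m_1-m_0\le\gamma(G)+C_M$, and hence $m_1-m_0\le\gamma(\varphi_H)+C_M$. Applying this to $kH$, for a positive integer $k$, yields
\[
k(m_1-m_0)\le\gamma(\varphi_H^k)+C_M\le k\gamma(\varphi_H)+C_M .
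\]
Divide by $k$ and let $k\to\infty$.
\end{proof}

\begin{rem}
Taking $x=1$ in \eqref{eq:x} shows that every cutting set is heavy in the sense of Entov and Polterovich \cite{EP09}.
\end{rem}

\subsection{Splittings and cutting sets}\label{sec:split}
\begin{proof}[Proof of Lemma \ref{lem:split}]
Let $\pi$ act on a tree $\mathcal T$ without inversions or fixed point. Since $\pi$ is finitely generated, some $g\in\pi$ translates along an axis \cite[I.6.5]{Ser}. Choose an edge $e$ on this axis, and collapse all edges outside the orbit of $e$. The element $g$ still acts by a translation on the new tree, which we again call $\mathcal T$. Every vertex then has an infinite orbit, so its stabiliser has infinite index.

The action on $\Mt$ is free and $\mathcal T$ is contractible, so there is a continuous equivariant map $f\colon\Mt\to\mathcal T$. Identify every open edge with $(-1,2)$, equivariantly. Then $f$ induces a continuous proper map $\tau\colon V'\to(-1,2)$ on an open set $V'\subset M$. By a uniformly small change of $\tau$ on a compact subset of $V'$, and the corresponding change of $f$, we may assume that $\tau$ is smooth on $V=\tau^{-1}(0,1)$.

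Fix $c\in(0,1)$, and delete from each edge of $\mathcal T$ the point with coordinate $c$. Each remaining component contains exactly one vertex. A lift of a component of $M\setminus\tau^{-1}(c)$ is mapped by $f$ into one of these components. Its stabiliser therefore fixes a vertex, and has infinite index. This stabiliser is the image of the fundamental group of the component, so $\tau^{-1}(c)$ is cutting.
\end{proof}

\section{Chain level constructions}\label{sec:chain}

\subsection{Statement of the cochain-level results}
By (S1), Theorem \ref{thm:local} follows once we show that $\rho(\pt,H)\ge0$ whenever $H>0$ on $S^1\times Z$. Fix such an $H$, and choose $\eta>0$ and an open set $U\supset Z$ on which $H>\eta$. Choose a compact codimension zero submanifold with boundary $K\subset M\setminus Z$ whose interior contains $M\setminus U$. Choose also a smooth function $W^0\ge0$, supported in the interior of $K$, with $\eta-W^0<H$ on $M\setminus U$.

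Let $F_0\colon M\to[0,\eta]$ be a Morse function with no critical points on $\partial K$ or on the boundary of $\{W^0>0\}$. After scaling it down, we may assume that:
\begin{itemize}
\item its $1$-periodic orbits are its critical points, and are non-degenerate;
\item its trajectories through $\partial K$ miss the support of $W^0$ for times $|t|\le1$.
\end{itemize}
Put $W=(1+w)W^0$, where $w$ is a small generic positive function on $S^1\times M$, and set
\[
F_1=F_0-W,\qquad m=\max W .
\]
Orbits of $F_1$ which meet $\{W^0>0\}$ are non-degenerate by genericity. The others are critical points of $F_0$ outside the support of $W^0$, and are non-degenerate too. No $1$-periodic orbit of $F_0$ or $F_1$ meets $\partial K$. Since $F_1\le H$, it suffices to prove
\begin{equation}\label{eq:goal}
\rho(\pt,F_1)\ge0 .
\end{equation}

Lift all of these objects, and a Riemannian metric, to $\Mt$. Let $\{K_j\}_{j\in I}$ be the components of the preimage of $K$. They form a locally finite family. Let $W_j$ be equal to $W$ on $K_j$ and to zero elsewhere. For any subset $S\subset I$, define
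\[
K_S=\bigcup_{j\in S}K_j,\qquad F_S=F_0-\sum_{j\in S}W_j .
\]
The $1$-periodic orbits of $F_S$ are those of $F_1$ inside $K_S$, together with those of $F_0$ outside $K_S$.

Let $C_S$ be the space of series $\sum_xc_x\,x$ over these orbits, with $c_x\in\Lambda$ and $\val c_x\to+\infty$. Let $C_S^+$ be the submodule of series of non-negative valuation. Thus $C_\emptyset$ and $C_I$ are the Floer complexes of $F_0$ and $F_1$ on $M$ with coefficients in $\Lambda\langle\pi\rangle$.

In Section \ref{sec:operations} we construct differentials on the modules $C_S^+$, and continuation maps
\[
\kappa\colon C_S^+\to C_{S'}^+\qquad(S'\subset S).
\]
On cohomology, these maps are independent of choices and compatible with composition. We say that a class in $H(C_\emptyset^+)$ \emph{lifts to $S$} if it lies in the image of $H(C_S^+)$.

\begin{lem}[Gluing]\label{lem:glue}
A class which lifts to each of two disjoint sets $S$ and $S'$ lifts to $S\cup S'$.
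\end{lem}

\begin{lem}[Distant wells]\label{lem:far}
There is a constant $R$, independent of $S$, with the following property. Suppose that a cocycle $y\in C_\emptyset^+$ is congruent modulo $T^mC_\emptyset^+$ to a combination of orbits at distance at least $R$ from $K_S$. Then $[y]$ lifts to $S$.
\end{lem}

Forgetting the lift of an orbit defines chain maps
\[
\mathrm{pr}\colon C_\emptyset\to CF(F_0),\qquad\mathrm{pr}\colon C_I\to CF(F_1),
\]
which do not decrease valuations.

\begin{lem}[The point class]\label{lem:point}
There is a cocycle $y\in C_\emptyset^+$ such that $\mathrm{pr}(y)$ represents $\pt$, and such that $[gy]=[y]$ in $H(C_\emptyset^+)$ for every $g\in\pi$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Take $y$ from Lemma \ref{lem:point}, and fix $p\in\Mt$. By the definition of the completion, $y$ is congruent modulo $T^m$ to a finite sum. This sum is supported in some ball $B(p,r)$.

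Fix $j\in I$, and let $\pi_j$ be the stabiliser of $K_j$. It has infinite index, because $K\subset M\setminus Z$. It acts cocompactly on $K_j$, so $K_j$ lies within a bounded distance of $\pi_jp$. Since $\pi$ acts properly, only finitely many cosets $\pi_jg$ have $gp$ within a given distance of $\pi_jp$. Hence some $gp$ has distance greater than $r+R$ from $K_j$. Lemma \ref{lem:far} shows that $[y]=[gy]$ lifts to $\{j\}$.

Let $S_0$ be the finite set of indices $j$ for which $K_j$ meets $B(p,r+R)$. By Lemma \ref{lem:glue} and induction, $[y]$ lifts to $S_0$. By Lemma \ref{lem:far}, it lifts to $I\setminus S_0$. A last application of Lemma \ref{lem:glue} shows that it lifts to $I$.

We have found a cocycle $y'\in C_I^+$ with $[\kappa y']=[y]$. We may compute $\kappa\colon C_I\to C_\emptyset$ using data pulled back from $M$, in which case it commutes with $\mathrm{pr}$. The continuation map on $M$ is compatible with the PSS isomorphisms, so $\mathrm{pr}(y')$ represents $\pt$ in $CF(F_1)$. Its valuation is non-negative, which proves \eqref{eq:goal}.
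\end{proof}

\subsection{Continuous operations}\label{sec:operations}
We consider Equation \eqref{eq:floer} in $\Mt$, for compatible almost complex structures $J_{s,t}$ and Hamiltonians
\[
H_s=F_0-\sum_{j\in I}\lambda_j(s)W_j,\qquad\lambda_j\colon\bR\to[0,1].
\]
We call $(H_s,J_{s,t})$ a \emph{datum} if the following conditions hold.
\begin{enumerate}
\item[(D1)] Outside at most four \emph{exceptional} intervals of length one, it is locally independent of $s$, and each $\lambda_j$ equals $0$ or $1$.
\item[(D2)] The derivatives of each order of $\lambda_j$ and $J_{s,t}$ are bounded, and the metrics $\omega(\cdot,J_{s,t}\cdot)$ are comparable to the given one, with constants fixed once and for all.
\item[(D3)] $\int_\bR\max\big(0,\sup_j\lambda_j'(s)\big)\,ds\le1$.
\end{enumerate}
A datum is \emph{monotone} if every $\lambda_j$ is non-increasing. Equation \eqref{eq:energy} gives
\begin{equation}\label{eq:loss}
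E(u)\ge\Eg(u)-m\ \text{ for all data},\qquad E(u)\ge\Eg(u)\ \text{ for monotone data}.
\end{equation}
The following two estimates are proved in Appendix \ref{sec:app}. Their constants do not depend on the datum.

\begin{prop}\label{prop:iso}
There is a constant $C$ such that every finite energy solution satisfies $\diam(\operatorname{im}u)\le C(1+\Eg(u))$.
\end{prop}

\begin{lem}\label{lem:gap}
There is $\epsilon>0$ such that every solution for a monotone datum has $E(u)=0$ or $E(u)\ge\epsilon$.
\end{lem}

By \eqref{eq:loss} and Proposition \ref{prop:iso}, the solutions with a given input and bounded topological energy lie in a compact subset of $\Mt$. Gromov--Floer compactness therefore applies as on a closed manifold.

Transversality is obtained by perturbing $J$ as in \cite{FHS,HS}. There are countably many moduli spaces, and all curves have relatively compact image. We may thus use small perturbations decaying at infinity, and preserve (D2). For $F_\emptyset$ and $F_I$, we use regular structures pulled back from $M$. Solutions which do not depend on $s$, and lie where $H_s$ does not depend on $s$, are automatically regular.

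Our families of almost complex structures have at most three parameters: $s$, $t$ and the parameter of a homotopy. In a generic such family, a simple sphere of class $A$ exists only if $2n+2c_1(A)-3\ge0$. Condition \eqref{eq:semipos} then excludes spheres of negative Chern number. The remaining sphere bubbles occur in codimension at least two, as in \cite{HS,Sei}.

It follows that there are finitely many rigid solutions for each input and energy bound. The weighted count sends each generator to an element of the completion, of valuation at least $-m$. It thus extends to a continuous operator. The usual description of the boundaries of one-dimensional moduli spaces gives the usual identities among these operators.

Data independent of $s$ define the differential $d$. Monotone data define $\kappa$. One-parameter families of monotone data define the homotopies which show that $\kappa$ is independent of choices and compatible with composition. By \eqref{eq:loss}, all of these operators preserve the submodules $C_S^+$.

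\subsection{Gluing}
Fix a non-decreasing smooth function $\beta$ with $\beta=0$ on $(-\infty,0]$ and $\beta=1$ on $[1,\infty)$.

\begin{proof}[Proof of Lemma \ref{lem:glue}]
For $\ell\in\bR$, consider the monotone datum with $\lambda_j=1-\beta(s+\ell)$ for $j\in S$, with $\lambda_j=1-\beta(s-\ell)$ for $j\in S'$, and with $\lambda_j=0$ otherwise. This family defines a homotopy between the two compositions in the square
\[
\begin{array}{ccc}
C^+_{S\cup S'}&\longrightarrow&C^+_S\\
\downarrow&&\downarrow\\
C^+_{S'}&\longrightarrow&C^+_\emptyset .
\end{array}
\]
Let $(A,D)$ be the total complex of this homotopy commutative square. We claim that it is acyclic.

By Lemma \ref{lem:gap}, only solutions with $E(u)=0$ contribute to $A/T^\epsilon A$. By \eqref{eq:loss}, they are independent of $s$. No orbit meets $\partial K_S$, so $A/T^\epsilon A$ is the direct sum of two complexes, spanned by the orbits inside and outside $K_S$ respectively. In both, the internal differentials vanish.

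The horizontal arrows change the Hamiltonian only in $K_{S'}$, so they are the identity on the first summand. The vertical arrows change it only in $K_S$, so they are the identity on the second. The total complex of a square with two parallel isomorphisms is acyclic. Hence $A/T^\epsilon A$ is acyclic.

If $Dz_0=0$ in $A$, we may therefore write $z_0=Dv_0+T^\epsilon z_1$. Since $A$ is torsion free, $Dz_1=0$. Iterating, and using completeness, we obtain
\[
z_0=D\Big(\sum_{k\ge0}T^{k\epsilon}v_k\Big).
\]
This proves the claim. It follows that the sequence
\[
H(C^+_{S\cup S'})\to H(C^+_S)\oplus H(C^+_{S'})\to H(C^+_\emptyset)
\]
is exact, where the second map is the difference of the continuation maps. Two lifts of the same class form an element of its kernel, and so come from $H(C^+_{S\cup S'})$.
\end{proof}

\subsection{Distant wells}
\begin{proof}[Proof of Lemma \ref{lem:far}]
Set $R=C(m+1)$, with $C$ from Proposition \ref{prop:iso}. The datum $H_s=F_0-\beta(s)\sum_{j\in S}W_j$ defines a chain map $\kappa'\colon C_\emptyset\to C_S$.

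Next consider data $F_0-\lambda(s)\sum_{j\in S}W_j$, where $\lambda$ rises from $0$ and then returns to $0$. Take a family which starts at $\lambda\equiv0$, raises the height of $\lambda$ to $1$, and then stretches its plateau to infinite length. This gives an operator $h$ on $C_\emptyset$ with
\begin{equation}\label{eq:homotopy}
\mathrm{id}+\kappa\kappa'=dh+hd .
\end{equation}
By \eqref{eq:loss}, $\kappa'$ and $h$ lower valuations by at most $m$.

Let $u$ contribute to one of these two operators, with input at distance at least $R$ from $K_S$. If $u$ misses $K_S$, then $\partial_sH_s$ vanishes along $u$, and $E(u)=\Eg(u)\ge0$. If $u$ meets $K_S$, its image has diameter at least $R$. Proposition \ref{prop:iso} then gives $\Eg(u)\ge m$, and again $E(u)\ge0$.

The hypothesis on $y$ therefore implies that $\kappa'y\in C_S^+$ and $hy\in C_\emptyset^+$. Equation \eqref{eq:homotopy} shows that $[y]=[\kappa\kappa'y]$ in $H(C_\emptyset^+)$.
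\end{proof}

\subsection{The point class}
\begin{proof}[Proof of Lemma \ref{lem:point}]
All data in this proof are pulled back from $M$. The PSS image of $\pt$ counts rigid solutions for $H_s=\beta(s)F_0$ which converge, as $s\to-\infty$, to a given generic point \cite{PSS}. Lift that point to $p\in\Mt$. The solutions lift uniquely, and their weighted count is a cocycle $y_p\in C_\emptyset$ such that $\mathrm{pr}(y_p)$ represents $\pt$. Since $F_0\ge0$, each solution has
\[
E(u)=\Eg(u)+\iint\beta'(s)F_0(u)\,ds\,dt\ge0,
\]
so $y_p\in C_\emptyset^+$. By equivariance, $gy_p=y_{gp}$.

Now choose a generic path from $p$ to $gp$, and count rigid solutions whose limit at $-\infty$ lies on it. This gives a cochain whose differential is $y_p+y_{gp}$. The same energy identity shows that this cochain lies in $C_\emptyset^+$. We take $y=y_p$.
\end{proof}

\appendix
\section{A reverse isoperimetric inequality for cylinders}\label{sec:app}

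Let $u$ be a finite energy solution for any datum. For $i\in\bZ$, put $Q_i=[i,i+1]\times S^1$, and let $E_i$ be the geometric energy of $u$ on $[i-1,i+2]\times S^1$. Thus $\sum_iE_i=3\Eg(u)$.

\subsection{Segments of small energy}
Let $\mathcal O$ be the set of $1$-periodic orbits of $F_0$ and $F_1$ in $\Mt$. It is finite modulo $\pi$. Fix $r_0>0$, smaller than the injectivity radius, such that distinct elements of $\mathcal O$ are at uniform distance more than $3r_0$.

\begin{lem}\label{lem:small}
For each $\delta>0$ there is $e>0$, independent of the datum, such that $E_i<e$ implies:
\begin{enumerate}
\item $|\partial_su|\le\delta$ on $Q_i$;
\item for each non-exceptional $s\in[i,i+1]$, the loop $u(s,\cdot)$ lies within $\delta$ of an element of $\mathcal O$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that a sequence of counterexamples has $E_i\to0$. Translate in $s$ so that $i=0$, and apply deck transformations so that $u(0,0)$ stays in a compact set. By (D2), a subsequence of the data converges on compact sets. Since the energy tends to zero, there is no bubbling, and a subsequence of the solutions converges smoothly near $Q_0$. The limit has zero energy, so is independent of $s$. This proves (1).

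Along non-exceptional values of $s$, the Hamiltonians have the form $F_S$. A subsequence of these is eventually constant on each compact set. The limiting loop is then an orbit of some $F_S$, and so belongs to $\mathcal O$. This proves (2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
Apply Lemma \ref{lem:small} with $\delta=r_0/5$, and suppose that $E(u)<e$. By \eqref{eq:loss}, every $E_i$ is less than $e$. The exceptional intervals have total length at most four, so every loop $u(s,\cdot)$ lies within $r_0$ of an element of $\mathcal O$. By continuity, this is the same element $x$ for all $s$.

Hence $x_-=x_+=x$, and $u$ is homotopic to the constant cylinder relative to its ends. Equation \eqref{eq:energy} shows that $E(u)$ is either $0$ or $\int_0^1W_t(x(t))\,dt$. The latter takes finitely many values as $x$ ranges over $\mathcal O$. Choose $\epsilon$ smaller than $e$ and than all the positive ones.
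\end{proof}

\subsection{The diameter estimate}
\begin{proof}[Proof of Proposition \ref{prop:iso}]
We first show that, for a uniform constant $C_1$,
\begin{equation}\label{eq:segment}
\diam u(Q_i)\le C_1(1+E_i).
\end{equation}
The graph of $u$ is holomorphic for the almost complex structure on $\bR\times S^1\times\Mt$ determined by the datum. The product metric has bounded geometry, and by (D2) these structures have uniformly bounded derivatives. The monotonicity lemma \cite[\S4.3]{Sik} therefore gives uniform constants $0<r_1<1$ and $c>0$ such that any ball of radius $r_1$ centred on the graph contains at least area $c$ of the graph.

Equation \eqref{eq:floer} bounds the area of the graph over $[i-1,i+2]\times S^1$ by a uniform multiple of $1+E_i$. The size of any $2r_1$-separated subset of the graph over $Q_i$ thus has a bound of the same form. This part of the graph is connected, which gives \eqref{eq:segment}.

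Now take $e$ from Lemma \ref{lem:small} with $\delta=r_0$. Call $i$ \emph{bad} if $E_i\ge e$ or if $[i,i+1]$ meets an exceptional interval. The number $N$ of bad indices is at most $3\Eg(u)/e+12$.

The other segments form at most $N+1$ maximal runs. Over each run, the loops $u(s,\cdot)$ stay within $r_0$ of a single element of $\mathcal O$. The image of a run therefore has diameter at most a uniform constant $C_2$. Adding these bounds to \eqref{eq:segment} for the bad segments, we conclude that
\[
\diam(\operatorname{im}u)\le C_1\big(N+3\Eg(u)\big)+C_2(N+1)\le C\big(1+\Eg(u)\big).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abo} M. Abouzaid, \emph{Homological mirror symmetry without correction}, J. Amer. Math. Soc. 34 (2021).
\bibitem{EP03} M. Entov and L. Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003).
\bibitem{EP09} M. Entov and L. Polterovich, \emph{Rigid subsets of symplectic manifolds}, Compos. Math. 145 (2009).
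\bibitem{FHS} A. Floer, H. Hofer and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995).
\bibitem{Gro} Y. Groman, \emph{Floer theory and reduced cohomology on open manifolds}, Geom. Topol. 27 (2023).
\bibitem{GS} Y. Groman and J. Solomon, \emph{A reverse isoperimetric inequality for $J$-holomorphic curves}, Geom. Funct. Anal. 24 (2014).
\bibitem{HS} H. Hofer and D. Salamon, \emph{Floer homology and Novikov rings}, in The Floer Memorial Volume, Birkh\"auser, 1995.
\bibitem{KS} A. Kislev and E. Shelukhin, \emph{Bounds on spectral norms and barcodes}, Geom. Topol. 25 (2021).
\bibitem{LM} F. Lalonde and D. McDuff, \emph{Hofer's $L^\infty$-geometry: energy and stability of Hamiltonian flows I, II}, Invent. Math. 122 (1995).
\bibitem{LP} F. Lalonde and C. Pestieau, \emph{Stabilisation of symplectic inequalities and applications}, Amer. Math. Soc. Transl. Ser. 2, 196 (1999).
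\bibitem{Mai} P.-A. Mailhot, \emph{The spectral diameter of a Liouville domain and its applications}, J. Symplectic Geom. (2024).
\bibitem{MSV} C. Y. Mak, Y. Sun and U. Varolgunes, \emph{A characterization of heaviness in terms of relative symplectic cohomology}, J. Topol. 17 (2024).
\bibitem{McD} D. McDuff, \emph{Monodromy in Hamiltonian Floer theory}, Comment. Math. Helv. 85 (2010).
\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem{Oh} Y.-G. Oh, \emph{Construction of spectral invariants of Hamiltonian paths on closed symplectic manifolds}, in The Breadth of Symplectic and Poisson Geometry, Birkh\"auser, 2005.
\bibitem{Ost} Y. Ostrover, \emph{A comparison of Hofer's metrics on Hamiltonian diffeomorphisms and Lagrangian submanifolds}, Commun. Contemp. Math. 5 (2003).
\bibitem{PSS} S. Piunikhin, D. Salamon and M. Schwarz, \emph{Symplectic Floer--Donaldson theory and quantum cohomology}, in Contact and Symplectic Geometry, Cambridge Univ. Press, 1996.
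\bibitem{Pol} L. Polterovich, \emph{Hofer's diameter and Lagrangian intersections}, Int. Math. Res. Not. (1998).
\bibitem{PS} L. Polterovich and E. Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. 159 (2023).
\bibitem{Py} P. Py, \emph{Quelques plats pour la m\'etrique de Hofer}, J. Reine Angew. Math. 620 (2008).
\bibitem{Sch} M. Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. 193 (2000).
\bibitem{Sei} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).
\bibitem{Ser} J.-P. Serre, \emph{Trees}, Springer, 1980.
\bibitem{Sik} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, in Holomorphic Curves in Symplectic Geometry, Birkh\"auser, 1994.
\bibitem{Tan} S. Tanny, \emph{A max inequality for spectral invariants of disjointly supported Hamiltonians}, J. Symplectic Geom. 20 (2022).
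\bibitem{Ush08} M. Usher, \emph{Spectral numbers in Floer theories}, Compos. Math. 144 (2008).
\bibitem{Ush} M. Usher, \emph{Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\bibitem{Var} U. Varolgunes, \emph{Mayer--Vietoris property for relative symplectic cohomology}, Geom. Topol. 25 (2021).
\end{thebibliography}
\end{document}
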